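\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{enumerate}
\usepackage[margin=1.05in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dv}{div}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\centerline{{\bf Davie's uniqueness theorem for critical drifts}}

\vskip .2in
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\centerline{{\bf Abstract}}
\vskip .1in

For $d\ge2$ we show that Davie's path-by-path uniqueness theorem holds for all drifts in $L^q_tL^p_x$ if and only if $d/p+2/q\le1$ and $(p,q)\ne(d,\infty)$. At the excluded point, for $d\ge3$, the theorem remains true for time-independent drifts in $L^d$. It fails for some arbitrarily small divergence-free drifts in $C_tL^d_x$, and so does uniqueness in law.

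AMS Subject Classification: 60H10, 60H50, 34F05, 35Q84.

Keywords: Brownian motion, path-by-path uniqueness, critical drift, convex integration

\vskip .2in

\section{Introduction}

Let $W$ be a Brownian motion in $\R^d$ and let $b\colon[0,1]\times\R^d\to\R^d$ be Borel. We study the equation
\begin{equation}\label{eq:main}
X_t=x+W_t-W_s+\int_s^tb(r,X_r)\,dr
\end{equation}
for one Brownian path at a time. A solution on $[s,s']$ is any continuous function for which the integral converges absolutely and \eqref{eq:main} holds. We say that $b$ has the \emph{Davie property} if, for almost every path, there is exactly one solution for all $0\le s<s'\le1$ and all $x$. We say that $b$ \emph{generates a flow of order $\nu$} if, in addition, the solutions $X_{s,t}(x)$ are adapted and jointly continuous, and the maps $X_{s,t}$ are homeomorphisms which are locally $\nu$-H\"older uniformly in $s,t$.

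Davie \cite{D} proved uniqueness for almost all paths when $b$ is bounded. Shaposhnikov \cite{S} found a shorter proof, based on the H\"older regularity of the flow, and treated some unbounded H\"older drifts. Anzeletti, L\^e and Ling \cite{ALL} established the Davie property for $b\in L^q_tL^p_x$ under the Krylov--R\"ockner condition \cite{KR}, $d/p+2/q<1$ with $p,q\in(2,\infty)$. The recent extensions to multiplicative and fractional noise \cite{HL,BLM} are also subcritical.

On the critical line $d/p+2/q=1$, path-by-path uniqueness among Lagrangian flows was proved in \cite{BFGM}. Strong solutions were constructed by Krylov \cite{K1} for $b\in L^d(\R^d)$, by R\"ockner and Zhao \cite{RZ} for $2<q<\infty$ and for $b\in C_tL^d_x$ (in all these cases $d\ge3$), and for wider classes in \cite{K2,KM,LZ}. The uniqueness statements in these five papers concern adapted solutions. For time-dependent drifts they require the solutions to obey a Krylov-type occupation estimate, except under additional assumptions as in \cite{K2}. Whether this restriction can be removed is asked in \cite[Remark 1.2(iii)]{RZ}.

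We prove the following three theorems.

\begin{theorem}\label{th:lps}
Let $d\ge2$ and $p,q\in[1,\infty]$. Every Borel drift in $L^q([0,1],L^p(\R^d))$ has the Davie property if and only if
$$\frac dp+\frac2q\le1\quad\text{and}\quad(p,q)\ne(d,\infty).$$
In that case every such drift generates a flow of every order $\nu<1$.
\end{theorem}

\begin{theorem}\label{th:aut}
Let $d\ge3$. There is $\eps_d>0$ such that $b$ generates a flow of order $1/2$ whenever $|b(t,x)|\le V(x)$ with $V$ Borel and
$$\limsup_{\lambda\to\infty}\lambda\,|\{V>\lambda\}|^{1/d}<\eps_d.$$
If this upper limit is zero, in particular if $V\in L^d+L^\infty$, then $b$ generates a flow of every order $\nu<1$.
\end{theorem}

\begin{theorem}\label{th:counter}
Let $d\ge3$, $\eps>0$ and $y_1,y_2\in\R^d$. There is a divergence-free drift $b\in C([0,1],L^d(\R^d))$ of norm at most $\eps$ such that, for $s=0$ and every $x$, the equation \eqref{eq:main} has a weak solution with $X_1=y_1$ a.s.\ and a weak solution with $X_1=y_2$ a.s. For $d=2$ the same holds with $L^\infty([0,1],L^2(\R^2))$ in place of $C([0,1],L^d(\R^d))$.
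\end{theorem}

Thus the answer to the question of R\"ockner and Zhao is positive for $q<\infty$ and negative for $C_tL^d_x$. Nonuniqueness in law was known for supercritical drifts \cite{GG,LR}; those of L\"u and R\"ockner \cite{LR} belong to $C_tL^p_x$ with $p<d$. Luo and Zhao \cite{LZ} constructed a large drift in $L^\infty_tL^d_x$ with a unique weak solution and no strong one. Drifts in $L^2(\R^2)$ and in $C_tL^2(\R^2)$ are not settled here.

The positive results use the comparison with a flow from \cite{VK,S}, the sewing along paths of bounded variation from \cite{CG,ALL}, and the energy method for moments of derivatives from \cite{BFGM}. For $q<\infty$ these suffice, once time is measured by $\int\|b(t)\|_p^q\,dt$. Theorem \ref{th:aut} needs a new estimate of Aleksandrov--Krylov type, valid simultaneously for all perturbations of $W$ of bounded variation (Proposition \ref{pr:occ}). To hold $W$ near a fixed point a perturbation has to bend, and a path of finite length cannot bend much on many scales; a related idea appears in \cite{AB}. Theorem \ref{th:counter} is proved by convex integration with moving bumps and the superposition principle, as in \cite{MS,BCD,LR}. The new feature is that each step removes only a small fraction of the error. A step of size $\eps_k$ in $L^d$ removes a fraction $c\eps_k^2$, and for $d\ge3$ one can have $\sum\eps_k^2=\infty$ while $\sum\eps_k^d<\infty$.

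\section{Auxiliary results}

We denote by $B(z,r)$ the closed ball, and put $B_r=B(0,r)$, $\langle x\rangle=(1+|x|^2)^{1/2}$ and $\varpi(x)=\langle x\rangle^{-d-1}$. We abbreviate $\int_If(t,Y_t)\,dt$ to $\int_If(Y)$. Fix a smooth probability density $\psi$ supported in $B_1$ with $\mathcal I:=\int|\nabla\psi|^2/\psi<\infty$, and let $\psi_r=r^{-d}\psi(\cdot/r)$. The letter $g$ stands for an integrable function on $[0,1]$ with $g\ge1$.

A Borel function $f(t,x)$ \emph{has the form bound $(\delta,g)$} if for almost all $t$
$$\|f(t,\cdot)\varphi\|_2^2\le\delta\|\nabla\varphi\|_2^2+g(t)\|\varphi\|_2^2,\qquad\varphi\in C_c^\infty(\R^d).$$
For $\kappa\ge0$, the class $\HH(\kappa,g)$ consists of the functions that have the form bound $(\delta,\delta^{-\kappa}g)$ for every $\delta\in(0,1]$. It contains all functions bounded by $1$.

We call $f$ \emph{regular} if it is bounded, compactly supported, and Lipschitz in $x$ uniformly in $t$. A function with a form bound is the limit in $L^1_{\rm loc}$ of its \emph{standard approximations} $(f1_{\{|f|\le n,\,|x|\le n\}})*\psi_{1/n}$, where the convolution is in $x$. These are regular and, by Jensen's inequality, inherit all form bounds of $f$. A further mollification in $t$ only mollifies $g$.

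\begin{lemma}\label{le:morrey}
Let $\sigma\in(0,2]$ and suppose that $\int_{B(x,\rho)}|f|^2\le a\rho^{d-2+\sigma}$ for all $x\in\R^d$ and $\rho\le1$. Then for $\delta\in(0,1]$
$$\|f\varphi\|_2^2\le\delta\|\nabla\varphi\|_2^2+C(d,\sigma)\,\delta^{-2/\sigma}(1+a^{2/\sigma})\|\varphi\|_2^2 .$$
\end{lemma}

\begin{proof}
We may assume that $f$ is bounded. The hypothesis gives $e^{t\Delta}|f|^2\le Ca(t^{\sigma/2-1}+1)$, hence $(\lambda-\Delta)^{-1}|f|^2\le Ca\lambda^{-\sigma/2}$ for $\lambda\ge1$. By Schur's test the operator $|f|(\lambda-\Delta)^{-1}|f|$ on $L^2$ has norm at most $Ca\lambda^{-\sigma/2}$. Therefore
$$\|f\varphi\|_2^2\le Ca\lambda^{-\sigma/2}\bigl(\|\nabla\varphi\|_2^2+\lambda\|\varphi\|_2^2\bigr).$$
Take $\lambda=\max(1,(Ca/\delta)^{2/\sigma})$.
\end{proof}

The next lemma is a version of the energy method of \cite{BFGM}; see also \cite{KM,LZ}.

\begin{lemma}\label{le:energy}
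For every $n$ there are $\delta_0\in(0,1]$ and $C$, depending only on $d$ and $n$, with the following property. Let $u=u^0+u^1$ be a vector field and $A=A^0+A^1+\sum_l\partial_lF^l$ a field of $n\times n$ matrices, all the terms being smooth and compactly supported. Suppose that
$$\langle x\rangle^{-1}|u^0|+|\nabla u^0|+|A^0|\le g(t)$$
and that $G=|u^1|+|A^1|+\sum_l|F^l|$ has the form bound $(\delta_0,g)$. Let $\Phi$ be the flow of \eqref{eq:main} with drift $u$, and let $\partial_tM_{s,t}(x)=A(t,\Phi_{s,t}(x))M_{s,t}(x)$, $M_{s,s}={\rm Id}$. Then
$$\int|\E M_{s,t}(x)|^2\varpi(x)\,dx\le C\exp\Bigl(C\int_s^tg\Bigr).$$
\end{lemma}

\begin{proof}
The function $v(s,x)=\E M_{s,t}(x)$ is bounded together with its derivatives and solves
$$\partial_sv+\tfrac12\Delta v+u\cdot\nabla v+vA=0,\qquad v(t,\cdot)={\rm Id}.$$
Let $\|\cdot\|$ be the norm of $L^2(\varpi\,dx)$, and note that $|\nabla\varpi|\le C\varpi/\langle x\rangle$. Multiply the equation by $v\varpi$ and integrate by parts in the terms containing $\Delta$, $u^0$ and $\partial_lF^l$. This gives
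$$-\frac12\frac d{ds}\|v\|^2\le-\frac14\|\nabla v\|^2+Cg\|v\|^2+C\|Gv\|\bigl(\|\nabla v\|+\|v\|\bigr).$$
The form bound, applied to the entries of $v\varpi^{1/2}$, yields $\|Gv\|^2\le C\delta_0\|\nabla v\|^2+Cg\|v\|^2$. For small $\delta_0$ the gradient terms are absorbed, and Gronwall's inequality applies.
\end{proof}

Below $b_0$ always denotes a Borel vector field with
\begin{equation}\label{eq:lip}
|b_0(t,0)|\le g(t),\qquad|b_0(t,x)-b_0(t,y)|\le g(t)|x-y|.
\end{equation}

\begin{corollary}\label{cor:flow}
For every even $m>d$ there is $\delta_1=\delta_1(d,m)\in(0,1]$ such that the following holds. If $f$ is regular and has the form bound $(\delta_1,g)$, then the flow $\Phi$ with drift $b_0+f$ satisfies
$$\E\sup_{x,y\in B_R}\frac{|\Phi_{s,t}(x)-\Phi_{s,t}(y)|^m}{|x-y|^{m-d}}\le C(d,m,R,\|g\|_1).$$
\end{corollary}

\begin{proof}
Cutting off $b_0$ at a large distance preserves \eqref{eq:lip} up to a constant factor. By mollification and Fatou's lemma we may thus assume that the coefficients are smooth and compactly supported. The matrix $M=(\nabla\Phi)^{\otimes m}$ solves an equation as in Lemma \ref{le:energy}, where the entries of $A$ are linear combinations of the first derivatives of $b_0+f$. Every $(\partial_j\Phi^i)^m$ is an entry of $M$, so $\E\int|\nabla\Phi_{s,t}|^m\varpi\le C$. It remains to apply Morrey's inequality.
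\end{proof}

We now come to the substitute for Davie's basic estimate. Given $\kappa$ and $g$, put
$$\beta=\frac1{4+4\kappa},\qquad\alpha=1-\frac\beta4,\qquad\gamma=\frac\beta2,\qquad\omega([s,t])=\frac1{\|g\|_1}\int_s^tg.$$
For a continuous path $h$ on an interval $I$ let
$$[h]_I=\sup\Bigl\{k^{-\gamma}\sum_{l=1}^k|h_{t_l}-h_{t_{l-1}}|\colon\ k\ge1,\ t_0<\dots<t_k\text{ in }I\Bigr\}\le\Var_Ih.$$

\begin{proposition}\label{pr:aver}
To each $f\in\HH(\kappa,g)$ one can assign a functional $\Xi_f$ of $W$, with $\E\,\Xi_f^m\le C(d,m,\kappa,\|g\|_1)$ for all $m$, such that almost surely
\begin{align}
\int_I|f|(W+h)&\le\Xi_fR^{\frac{1-\alpha}2}\omega(I)^\beta\bigl(1+[h]_I^\alpha\bigr),\label{eq:a}\\
\Bigl|\int_If(W+h)-\int_If(W+h_s)\Bigr|&\le\Xi_fR^{\frac{1-\alpha}2}\omega(I)^\beta[h]_I^\alpha\label{eq:b}
\end{align}
for all $I=[s,t]$, all continuous $h$ with $[h]_I<\infty$, and all $R\ge1\vee\sup_I|h|$. The estimate \eqref{eq:b} also holds with $|f|$ in place of $f$. If $f_n\in\HH(\kappa,g)$ tend to $0$ in $L^1_{\rm loc}$, then $\E\,\Xi_{f_n}\to0$.
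\end{proposition}

\begin{proof}
We may take $f$ scalar. Put $F_I(x)=\int_If(W+x)$.

{\bf Step 1.} Let $f$ be smooth and compactly supported, and let $\lambda=\omega(I)^{-2\beta}\ge1$. Choosing $\delta=\delta_0\lambda^{-2}$, we see that $\lambda f$ has the form bound $(\delta_0,\delta_0^{-\kappa}g/\omega(I))$. Apply Lemma \ref{le:energy} on $I$ with $n=1$, $u=0$, and $A=\pm\lambda f$ or $A=\pm\lambda\partial_lf$. Since $W_s$ is independent of the increments of $W$ on $I$ and $\E\varpi(x-W_s)\le C\varpi(x)$, we obtain
$$\E\int\bigl(e^{\lambda|F_I|}+e^{\lambda|\partial_lF_I|}\bigr)\varpi\,dx\le C.$$
Hence $\E\int(|F_I|^m+|\nabla F_I|^m)\varpi\le C_m\omega(I)^{2\beta m}$ for all $m$. For $a\in(0,1)$ put
$$\|F\|_{(a)}=\sup_{R\ge1}R^{-\frac{1-a}2}\|F\|_{C^a(B_R)}.$$
Morrey's inequality with large $m$ gives $\E\|F_I\|_{(a)}^m\le C\omega(I)^{2\beta m}$. By mollification and Fatou's lemma this holds for all regular $f\in\HH(\kappa,g)$. Kolmogorov's continuity theorem, in the time $\omega([0,t])$, now shows that
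$$K_{a,\nu}(f)=\sup_I\omega(I)^{-\nu}\|F_I\|_{(a)},\qquad a<1,\quad\nu<2\beta,$$
has all moments bounded uniformly over such $f$.

{\bf Step 2.} Let $f$ be regular. Divide $I$ into $2^n$ intervals $J$ of equal $\omega$-measure and let $\Sigma_n$ be the sum of the values $F_J(h_{\min J})$. Then $\Sigma_0=\int_If(W+h_s)$ and $\Sigma_n\to\int_If(W+h)$. By H\"older's inequality,
$$|\Sigma_{n+1}-\Sigma_n|\le K_{\alpha,\beta}(f)R^{\frac{1-\alpha}2}\bigl(2^{-n}\omega(I)\bigr)^\beta\,2^{n(1-\alpha)}\bigl(2^{(n+1)\gamma}[h]_I\bigr)^\alpha.$$
This is summable, as $1-\alpha+\gamma<\beta$. Since $|f|$ is regular too, we get \eqref{eq:a} and \eqref{eq:b} with $\Xi_f=C(K_{\alpha,\beta}(f)+K_{\alpha,\beta}(|f|))$.

Suppose that regular $f_n\in\HH(\kappa,g)$ tend to $0$ in $L^1_{\rm loc}$. By Fubini's theorem the corresponding fields $F_I$ tend to $0$ in $L^1_{\rm loc}(\R^d)$, uniformly in $I$, for every path $W$. By the Arzel\`a--Ascoli theorem, a set of fields bounded in the norm $K_{a,\nu}$ with $a>\alpha$ and $\nu>\beta$ is precompact in the norm $K_{\alpha,\beta}$. Hence $\Xi_{f_n}\to0$ in probability, and so in $L^1$.

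{\bf Step 3.} Let $N\subset[0,1]\times\R^d$ be a Lebesgue null set. We claim that almost surely $\int_I1_N(W+h)=0$ for all $I$ and $h$ as above (compare \cite[Lemma 3.4]{S}). Take open sets $O_k\supset N$ with $|O_k|\to0$ and regular functions $0\le\phi_{k,n}\uparrow1_{O_k}$. Then \eqref{eq:a} holds for $1_N$ with the constant $\liminf_k\liminf_n\Xi_{\phi_{k,n}}$. This constant has expectation $0$ by Step 2 and Fatou's lemma.

For a general $f$, choose a subsequence $f_n$ of its standard approximations such that $f_n\to f$ almost everywhere and $\sum_n\E\,\Xi_{(f_{n+1}-f_n)/2}<\infty$. By \eqref{eq:a} and the claim, almost surely $f_n(\cdot,W+h)\to f(\cdot,W+h)$ in $L^1(I)$ for all $I$ and $h$. All the assertions pass to $f$ with $\Xi_f=\liminf_n\Xi_{f_n}$.
\end{proof}

\section{Main results}

We begin with the simpler case, which contains the positive part of Theorem \ref{th:lps}.

\begin{theorem}\label{th:general}
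Let $d\ge1$ and $b=b_0+b_1$, where $b_0$ satisfies \eqref{eq:lip} and $b_1\in\HH(\kappa,g)$. Then $b$ generates a flow of every order $\nu<1$.
\end{theorem}

This covers every drift with $|b(t,x)|\le M(t)$, $M\in L^2$, so the H\"older assumption in \cite[Theorem 3.1]{S} is not needed. It also covers the critical H\"older scale, whose subcritical part is treated in \cite{GG}. Indeed, let $q\in[1,2]$, $b(\cdot,0)\in L^1$, and
$$|b(t,x)-b(t,y)|\le M(t)|x-y|^{2/q-1},\qquad 1\le M\in L^q.$$
Then $b_0(t,\cdot)=b(t,\cdot)*\psi_{r(t)}$ with $r=M^{-q/2}$ has Lipschitz constant at most $CM^q$, and $|b-b_0|^2\le M^q$.

Theorems \ref{th:general} and \ref{th:aut} are both deduced from the next lemma. For $\tau\ge0$, we call $h$ a \emph{$\tau$-solution} on $[s,s']$ if
$$h_t=h_s+\int_s^{s\vee(t-\tau)}b(r,W_r+h_r)\,dr,\qquad t\in[s,s'],$$
the integral being absolutely convergent. For $\tau=0$ this says that $W+h$ solves \eqref{eq:main}.

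\begin{lemma}\label{le:crit}
Fix $\kappa$, $g$, a field $b_0$ satisfying \eqref{eq:lip}, a number $c\in(0,\beta/2]$ and an even $m\ge(4d+12)/c$. Let $f_k$ be regular. Put $b^k=b_0+f_k$ and $\Delta_k(h)=\int|b-b^k|(W+h)$, the integral being taken over the domain of $h$. Assume that
\begin{enumerate}[{1.}]
\item $2^{-k\beta/8}f_k\in\HH(\kappa,g)$, and all $f_k$ have a common form bound $(\delta_1(d,m),g')$;
\item almost surely, $\Delta_k(h)\to0$ for all continuous $h$ of bounded variation;
\item almost surely, for every $R$ there is $C$ such that all $\tau$-solutions with $|h_s|\le R$ satisfy $\Var h\le C$ and $\Delta_k(h)\le C2^{-ck}$ for all $k$.
\end{enumerate}
Then $b$ has the Davie property. The solutions are adapted, jointly continuous, and locally H\"older in $x$ of order $1-(d+6)/(cm)$ uniformly in $s,t$.
\end{lemma}

\begin{proof}
The constants below may depend on $W$ and on a bound for the initial points.

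{\bf Step 1.} For $\tau>0$ a $\tau$-solution with a given initial value is constructed in successive steps of length $\tau$; the integrals converge by condition 2. By condition 3 these functions have uniformly bounded variation and are equicontinuous. Let $h$ be a uniform limit of them as $\tau\to0$. One can pass to the limit in the integral of $b^k$, which is continuous in $x$. Letting $k\to\infty$ and using conditions 2 and 3, we see that $h$ is a $0$-solution.

{\bf Step 2.} Let the set $D_k$ divide $[0,1]$ into $2^k$ cells of equal $\omega$-measure, and let $\Phi^k$ be the flow with drift $b^k$. By Corollary \ref{cor:flow}, Proposition \ref{pr:aver} and the Borel--Cantelli lemma, the following holds almost surely. First, on each ball $B_R$,
\begin{equation}\label{eq:hol}
|\Phi^k_{u,v}(x)-\Phi^k_{u,v}(y)|\le C2^{3k/m}|x-y|^{1-d/m},\qquad u\le v\text{ in }D_k.
\end{equation}
Secondly, if $\omega(I)\le2^{-k}$, then \eqref{eq:a} and \eqref{eq:b} hold for $f_k$ with $\Xi_f\omega(I)^\beta$ replaced by $C\eta_k$, where $\eta_k=2^{-3k\beta/4}$. In particular, every solution $Y=W+h$ satisfies
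\begin{equation}\label{eq:short}
\Var_Ih\le\Delta_k(h)+C2^{-k}+C\eta_k\le C2^{-ck}\qquad\text{if }\omega(I)\le2^{-k}.
\end{equation}

Let $I=[u,v]$ be a cell in the domain of $Y$, and put $Z_t=\Phi^k_{u,t}(Y_u)$. Write
$$\mu_I=\Var_Ih,\qquad\nu_I=\Var_I(Z-W),\qquad\Delta_I=\int_I|b-b^k|(Y).$$
By \eqref{eq:a} we have $\nu_I\le C2^{-k}(1+\nu_I)+C\eta_k(1+\nu_I)^{(1+\alpha)/2}$. So $\nu_I\le1$ for large $k$, and $Z$ stays in a fixed ball. Now apply \eqref{eq:b} for $|f_k|$ to both $h$ and $Z-W$, which coincide at time $u$:
$$\nu_I\le C2^{-k}+\int_I|f_k|(Y)+C\eta_k(\mu_I+\nu_I)^\alpha\le C2^{-k}+\mu_I+\Delta_I+\tfrac12(\mu_I+\nu_I).$$
Here we used Young's inequality and $\eta_k^{1/(1-\alpha)}=2^{-3k}$. It follows that $\sum_I(\mu_I+\nu_I)\le C$. In the same way \eqref{eq:b} for $f_k$ gives
$$e_I:=|Y_v-Z_v|\le\Delta_I+C2^{-k}(\mu_I+\nu_I)+C\eta_k(\mu_I+\nu_I)^\alpha.$$
Since $\eta_k2^{k(1-\alpha)}=2^{-k\beta/2}$, H\"older's inequality shows that $\sum_Ie_I\le C2^{-ck}$.

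{\bf Step 3.} Let $u\le v$ be points of $D_k$ in the domain of $Y$. Summing the increments of $t\mapsto\Phi^k_{t,v}(Y_t)$ over the cells and using \eqref{eq:hol}, we get
$$|Y_v-\Phi^k_{u,v}(Y_u)|\le C2^{3k/m}\sum_Ie_I^{1-d/m}\le C2^{(2d+3)k/m}2^{-ck}\le C2^{-ck/2}.$$
Let $Y,Y'$ be solutions starting from $x,x'$ at time $s$. Apply the last estimate to the first and last points of $D_k\cap[s,t]$, and apply \eqref{eq:short} to the remaining parts of $[s,t]$. Together with \eqref{eq:hol} this gives, for all large $k$,
$$|Y_t-Y'_t|\le C2^{-ck/2}+C2^{3k/m}\bigl(|x-x'|+2^{-ck}\bigr)^{1-d/m}.$$
If $x=x'$, we let $k\to\infty$ and obtain uniqueness. Otherwise the choice $2^{-ck/2}\asymp|x-x'|$ gives the H\"older estimate. Joint continuity follows from this estimate, \eqref{eq:short} and the flow property. By uniqueness, the adapted approximations from Step 1 converge to the solution, so it is adapted.
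\end{proof}

The hypotheses of Theorems \ref{th:general} and \ref{th:aut} are invariant under the change $b\mapsto-b(1-t,x)$, and $W_{1-t}-W_1$ is a Brownian motion. So once Lemma \ref{le:crit} is shown to apply, it applies backwards in time as well, and the maps $X_{s,t}$ are homeomorphisms.

\begin{proof}[Proof of Theorem \ref{th:general}]
Choose standard approximations $f_k$ of $b_1$ with $\E\,\Xi_{(b_1-f_k)/2}\le4^{-k}$. Condition 1 of Lemma \ref{le:crit} holds for every $m$. By \eqref{eq:a}, almost surely $\Delta_k(h)\le C2^{-k}$ uniformly over $h$ with bounded supremum and variation. For a $\tau$-solution the function $v(t)=1+|h_s|+\Var_{[s,t]}h$ satisfies
$$v(t)\le v(s)+\int_s^tg(r)\bigl(|W_r|+v(r)\bigr)\,dr+2\,\Xi_{b_1}v(t)^{(1+\alpha)/2}.$$
The inequalities of Young and Gronwall bound $v$ in terms of $|h_s|$ and $W$. Thus conditions 2 and 3 hold with $c=\beta/2$.
\end{proof}

We turn to Theorem \ref{th:aut}; let $d\ge3$. Proposition \ref{pr:aver} is not available for $V\in L^d$, and we need another way to control the time that a solution spends where $V$ is large. Put $\sigma=1/(16d)$ and let $\alpha,\beta,\gamma$ correspond to $\kappa=2/\sigma$. We call a path $h$ \emph{$\rho$-straight} on an interval $I$ if
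$$\sum_{l=1}^k|h_{t_l}-h_{t_{l-1}}|\le|h_{t_k}-h_{t_0}|+\rho k^\gamma\qquad\text{for all }t_0<\dots<t_k\text{ in }I.$$
Taking $k=2$, we see that on such an interval $[s,t]$ the path lies in an ellipsoid with foci $h_s$ and $h_t$. Hence
\begin{equation}\label{eq:ell}
\operatorname{dist}\bigl(h_u,[h_s,h_t]\bigr)^2\le\rho\bigl(|h_t-h_s|+\rho\bigr),\qquad u\in[s,t].
\end{equation}

\begin{lemma}\label{le:cut}
Let $h$ be a continuous path of bounded variation on $[0,1]$. There are finite sets $\mathcal S_j\subset[0,1]$, $j\ge0$, with $\sum_j2^{-j}\#\mathcal S_j\le C\Var h$, such that $h$ is $(10\cdot2^{-j})$-straight on every interval whose interior misses $\mathcal S_j$.
\end{lemma}

\begin{proof}
For a finite set $\pi\subset(0,1)$ let $L(\pi)$ be the length of the polygon inscribed in $h$ at the times $\pi\cup\{0,1\}$. Put $\pi_{-1}=\emptyset$, and let $\pi_i$ maximize $L(\pi)-2^{-i}\#\pi$ over $\pi\supset\pi_{i-1}$; a maximizer exists by compactness. Adding $n$ points to $\pi_i$ increases $L$ by at most $n2^{-i}$.

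Let $c_i$ be the counting measure on $\pi_i\setminus\pi_{i-1}$, and write $|\cdot|$ for total mass. Then $2^{-i}|c_i|\le L(\pi_i)-L(\pi_{i-1})$, so $\sum_i2^{-i}|c_i|\le\Var h$. Put $\nu_j=\sum_{i>j}2^{-(1+\gamma)(i-j)}c_i$. We obtain $\mathcal S_j$ by adding to $\pi_j$ at most $|\nu_j|$ points, in such a way that every open interval missing them has $\nu_j$-measure at most $1$. Then
$$\sum_j2^{-j}\#\mathcal S_j\le\sum_i2^{-i}|c_i|\Bigl(2+\sum_{j<i}2^{-\gamma(i-j)}\Bigr)\le C\Var h.$$

Let $t_0<\dots<t_k$ and suppose that $J=(t_0,t_k)$ misses $\mathcal S_j$. Let $\ell_i$ be the length of the polygon inscribed at the times $(\pi_i\cap J)\cup\{t_0,t_k\}$. Then $\ell_j=|h_{t_k}-h_{t_0}|$, and the maximality of $\pi_{i-1}$ and $\pi_n$ gives
$$\ell_i-\ell_{i-1}\le(c_i(J)+2)2^{1-i},\qquad\sum_{l=1}^k|h_{t_l}-h_{t_{l-1}}|\le\ell_n+(k+1)2^{-n}.$$
Choose $n$ with $k\le2^{n-j}<2k$. Since $\sum_{j<i\le n}2^{-i}c_i(J)\le2^{-j}(2k)^\gamma\nu_j(J)$, the assertion follows.
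\end{proof}

Let $r_i=\Lambda^{-i}$, where $\Lambda=\Lambda(d)$ is a large integer chosen in the next proof. Let $\CC_i=\CC_i(h)$ be a set of least cardinality such that $h$ is $r_{i+2}$-straight on every interval of length at most $r_i^2$ whose interior misses $\CC_i$. Put
$$S_k(h)=\sum_{i\ge k}r_i\#\CC_i.$$
Suppose that $h=h'+h''$, where $h'$ has Lipschitz constant at most $\Lambda^{-2}/(4r_k)$. For $i\ge k$ the variation of $h'$ on an interval of length $r_i^2$ is at most $r_{i+2}/4$. So Lemma \ref{le:cut}, applied to $h''$, gives
\begin{equation}\label{eq:S}
S_k(h)\le C(d)\Var h''.
\end{equation}

\begin{lemma}\label{le:bump}
Let $j\ge0$, and let $f\ge0$ be a Borel function on $\R^d$ which vanishes outside $B(z,r_j/2)$ and satisfies
\begin{equation}\label{eq:bump}
\int_{B(x,\rho)}f^2\le\rho^{d-2}(\rho/r_j)^\sigma,\qquad x\in\R^d,\quad\rho\le r_j.
\end{equation}
There is a random variable $U\ge0$ with $\E U^2\le1$ such that almost surely the following holds. If $h$ is continuous and of bounded variation, $Y=W+h$, and $I_1,\dots,I_N$ are non-overlapping intervals with $Y(I_n)\subset B(z,1)$, then
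$$\sum_n\int_{I_n}f(Y)\le C(d)\,r_j\Bigl[\Lambda^{\frac{3j}4}(N+U)+\sum_{l=0}^j\Lambda^{\frac{3(j-l)}4}\#\{t\in\CC_l\colon Y_t\in B(z,r_l)\}\Bigr].$$
\end{lemma}

\begin{proof}
Divide $[0,1]$ into \emph{windows of level $i$}, of length $r_i^2$. A \emph{unit} in such a window $J$ is a nondegenerate closed interval $I\subset J$ with $Y(I)\subset B(z,r_i)$. With a constant $K$ to be chosen, put
$$\theta_i=Kr_j\Lambda^{3(j-i)/4},\qquad\Gamma_i(I)=\sum_{l=i}^j\theta_l\,\#\{t\in\CC_l\cap I^\circ\colon Y_t\in B(z,r_l)\}.$$
We prove the following by downward induction on $i\le j$. For each window $J$ of level $i$ there is $U_J\ge0$, depending only on the increments of $W$ on $J$, such that $\E(U_J+U_J^4)\le\Lambda^{-2}$ and
\begin{equation}\label{eq:ind}
\sum_{n=1}^N\int_{I_n}f(Y)\le\theta_i(N+U_J)+\sum_{n=1}^N\Gamma_i(I_n)
\end{equation}
for all $h$ and all non-overlapping units $I_1,\dots,I_N$ in $J$. The lemma is the case $i=0$.

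Cutting the units at the points of $\CC_i$ increases $N$ by the number that appears in the term $l=i$ of $\sum_n\Gamma_i(I_n)$. So we may assume that $N\ge1$ and that the interiors of the units miss $\CC_i$. Then $h$ is $r_{i+2}$-straight on each unit.

{\bf Step 1: the case $i=j$.} By translation and Brownian scaling we may suppose that $z=0$, $r_j=1$, $J=[0,1]$ and $W_0=0$. By Lemma \ref{le:morrey}, $f\in\HH(2/\sigma,C)$. On a unit $I$ we have $\sup_I|h|+[h]_I\le C(1+\sup|W|)$. Thus \eqref{eq:a} gives
$$\int_If(Y)\le\xi|I|^\beta\le K\bigl(1+(\xi/K)^{1/\beta}|I|\bigr),$$
where the moments of $\xi$ are bounded in terms of $d$. Take $U_J=(\xi/K)^{1/\beta}$ and $K=K(d,\Lambda)$ large.

{\bf Step 2: passing to smaller units.} Let $i<j$ and $\rho=r_{i+1}$. The window $J$ consists of $\Lambda^2$ windows $J'$ of level $i+1$. Cut each $J'$ into $M_{J'}$ \emph{elementary intervals}, at the successive times when $W$ has moved a distance $\rho/20$ since the previous cut. The law of $M_{J'}$ depends only on $d$ and has all moments.

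Suppose that $Y$ visits $B(z,\rho/2)$ during the intersection of a unit with an elementary interval, and let $s,t$ be the first and last such visits. Then $|h_t-h_s|\le1.1\rho$. By \eqref{eq:ell}, for large $\Lambda$ the path $Y$ stays within $\rho/5$ of the segment $[Y_s,Y_t]$ during $[s,t]$. So $[s,t]$, if nondegenerate, is a unit of level $i+1$. These new units do not overlap and carry the whole integral in \eqref{eq:ind}. Their number is at most $N+\sum_{J'}M_{J'}$.

Usually there are far fewer. Let $G$ be the event that
\begin{enumerate}[{(a)}]
\item the oscillation of $W$ on $J$ is at most $\Lambda^{1/8}r_i$, and all $M_{J'}\le\Lambda^{1/8}$;
\item for every line $\ell\subset\R^d$, at most $\Lambda^{3/8}$ windows $J'$ satisfy $\operatorname{dist}(W_{\min J'},\ell)\le\Lambda^{1/8}\rho$.
\end{enumerate}
On $G$, the increment of $h$ over a unit $I$ is at most $(2+\Lambda^{1/8})r_i$. By \eqref{eq:ell}, $h(I)$ then lies within $2\Lambda^{1/16}\rho$ of a line $\ell'$. If $Y$ visits $B(z,\rho/2)$ during $I\cap J'$, then $W_{\min J'}$ is within $\Lambda^{1/8}\rho$ of the line $z-\ell'$. Hence on $G$ each unit produces at most $\Lambda^{1/2}$ new units.

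We claim that $P(G^c)=O(\Lambda^{-n})$ for every $n$. For (a) this is clear. For (b), rescale so that $\rho=1$. The points $W_{\min J'}$ form a Gaussian random walk with $\Lambda^2$ steps, which on (a) stays within $\Lambda^{9/8}$ of its starting point. So it suffices to consider $\Lambda^C$ fixed lines, with the distance $2\Lambda^{1/8}$. A line has codimension at least $2$, so from any starting point the expected number of visits to such a tube is at most $C\Lambda^{1/4}\log\Lambda$. By the Markov property, the probability of more than $\Lambda^{3/8}$ visits is at most $C\exp(-c\Lambda^{1/8}/\log\Lambda)$. This proves the claim.

{\bf Step 3: the induction.} Apply \eqref{eq:ind} to the new units in each $J'$:
\begin{gather*}
\sum_n\int_{I_n}f(Y)\le\theta_i\bigl(\Lambda^{-1/4}N+\Sigma\bigr)+\sum_n\Gamma_{i+1}(I_n),\\
\Sigma=\Lambda^{-3/4}\Bigl(1_{G^c}\sum_{J'}M_{J'}+\sum_{J'}U_{J'}\Bigr).
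\end{gather*}
Since $\Lambda^{-1/4}N\le N-\frac12$, we get \eqref{eq:ind} with $U_J=(\Sigma-\frac12)_+$. We have $\sum_{J'}\E U_{J'}\le1$, so $U_J\le(\Sigma'-\frac14)_+$, where
$$\Sigma'=\Lambda^{-3/4}\Bigl(1_{G^c}\sum_{J'}M_{J'}+\Bigl|\sum_{J'}(U_{J'}-\E U_{J'})\Bigr|\Bigr).$$
The $U_{J'}$ are independent, and the sums of their second and of their fourth moments are at most $1$. Together with the bound on $P(G^c)$ this gives
$$\E(U_J+U_J^4)\le C\,\E(\Sigma')^4\le C\Lambda^{-3},$$
where $C$ depends only on $d$. This is at most $\Lambda^{-2}$ for large $\Lambda$.
\end{proof}

Put $c_0=\sigma/2$ and $\|h\|=1+|h_0|+\Var h$.

\begin{proposition}\label{pr:occ}
Let $k\ge0$ and let $E\subset\R^d$ be a Borel set with $|E|\le r_k^d$. There is a random variable $\xi_E\ge0$ with $\E\xi_E\le C$ such that almost surely, for all continuous $h$ of bounded variation,
$$\frac1{r_k}\int_0^11_E(W+h)\le C\sum_{l\ge0}\Lambda^{-c_0|k-l|}r_l\#\CC_l+r_k^{c_0}\Bigl(C\Var h+\xi_E\|h\|^{\frac{1+\alpha}2}\Bigr).$$
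The constant $C$ depends only on $d$.
\end{proposition}

\begin{proof}
Consider the nested grids of half-open cubes of diameter $r_j$, $j\in\mathbb Z$, and let $Q_j(x)$ be the cube of level $j$ containing $x$. The sequence $r_j^{-1/8}|E\cap Q_j(x)|$ tends to $0$ as $j\to\pm\infty$. The points of $E$ at which it vanishes identically form a null set, which we discard by Step 3 of the proof of Proposition \ref{pr:aver}. Let $E^j$ be the set of those $x\in E$ for which the sequence first attains its maximum at $j$. For $x\in E^j$ and all $l$,
$$|E\cap Q_l(x)|\le(r_l/r_j)^{1/8}|E\cap Q_j(x)|.$$
This has two consequences.

First, a cube of level $l\le j$ contains at most $\Lambda^{(j-l)/8}$ cubes of level $j$ that meet $E^j$. So a ball of radius $\rho\ge r_j$ contains at most $C(\rho/r_j)^{1/8}$ centres $z_Q$ of such cubes $Q$.

Secondly, $|E^j\cap B(x,\rho)|\le C\min(\rho^d,r_k^d(\rho/r_j)^{1/8})$. Take the geometric mean of the two bounds, with weight $\vartheta=(2\pm\sigma)/d$ on the second. Since $\vartheta/8\ge2\sigma$, a suitable choice of sign gives
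\begin{equation}\label{eq:int}
r_k^{-2}|E^j\cap B(x,\rho)|\le C\Lambda^{-\sigma|j-k|}\rho^{d-2}(\rho/r_j)^\sigma,\qquad\rho\le r_j.
\end{equation}

The set $E^-=\bigcup_{j<0}E^j$ satisfies \eqref{eq:int} with $j=0$, for the same reason. By Lemma \ref{le:morrey} and \eqref{eq:a}, its contribution is at most $Cr_k^{c_0}\Xi\|h\|^{(1+\alpha)/2}$, where $\E\,\Xi\le C$.

Let $j\ge0$ and $Y=W+h$. Divide $[0,1]$ into $N_0\le C(\Var h+M)$ intervals on which $Y$ has oscillation at most $1/2$; here $M$ depends only on $W$ and $\E M\le C$. Let $Q$ be a cube of level $j$ meeting $E^j$. By \eqref{eq:int}, the function $c\Lambda^{c_0|j-k|}r_k^{-1}1_{E^j\cap Q}$ satisfies \eqref{eq:bump}. Apply Lemma \ref{le:bump} to it, with those intervals on which $Y$ visits $Q$, and denote the resulting random variable by $U_Q$.

Now sum over the cubes visited by $Y$. Each interval is used at most $C\Lambda^{j/8}$ times, and each point of $\CC_l$ is counted at most $C\Lambda^{(j-l)/8}$ times. Put $\xi_j=\Lambda^{-j/8}\sum_Q\langle z_Q\rangle^{-1/4}U_Q$, where $Q$ runs over all cubes of level $j$ meeting $E^j$. The bound on the number of centres gives $\E\xi_j^2\le C$, and we obtain
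\begin{multline*}
\frac1{r_k}\int_0^11_{E^j}(Y)\le C\Lambda^{-c_0|j-k|}\Bigl[\sum_{l=0}^j\Lambda^{-\frac{j-l}8}r_l\#\CC_l\\
+r_j^{1/8}\Bigl(N_0+\xi_j\bigl(1+\sup|Y|\bigr)^{1/4}\Bigr)\Bigr].
\end{multline*}
Since $c_0<1/8$, summation over $j\ge0$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:aut}]
Let $\eps\le\Lambda^{-2}/4$ be larger than the upper limit in the theorem. We impose smallness conditions on $\eps$ that depend only on $d$. The sets $E_k=\{V>\eps/r_k\}$ satisfy $|E_k|\le r_k^d$ for all $k$ starting from some $k_0$, and $\xi=\sum_{k\ge k_0}r_k^{c_0/2}\xi_{E_k}$ is almost surely finite. Put $T_k=\int_0^1(V1_{E_k})(W+h)$. Since $V1_{E_k}\le\eps\Lambda\sum_{n\ge k}r_n^{-1}1_{E_n}$, Proposition \ref{pr:occ} gives, for $k\ge k_0$,
\begin{equation}\label{eq:T}
T_k\le C\eps\sum_{l=0}^k\Lambda^{-c_0(k-l)}S_l(h)+C\eps\,r_k^{c_0/2}\Bigl(\Var h+\xi\|h\|^{\frac{1+\alpha}2}\Bigr)
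\end{equation}
with $C=C(d)$. By \eqref{eq:S} with $h'=0$ we have $S_0(h)\le C\Var h$. Hence $S_l(h)\to0$, and $T_k\to0$ for every continuous $h$ of bounded variation.

Let $h$ be a $\tau$-solution with $|h_s|\le R$, extended to $[0,1]$ by constants. Then
$$\int_0^1|\dot h|\,1_{\{|\dot h|>\eps/r_k\}}\le T_k.$$
Consequently $\Var h\le\eps/r_{k_0}+T_{k_0}$. For small $\eps$, \eqref{eq:T} now bounds $\Var h$ by a constant depending only on $R$, $k_0$ and $W$. Moreover, \eqref{eq:S} gives $S_k(h)\le CT_k$. Put $A_k=\max_{l\le k}r_l^{-c_0/2}S_l(h)$. By \eqref{eq:T},
$$r_k^{-c_0/2}S_k(h)\le C\eps A_k+C',\qquad k\ge k_0,$$
where $C'$ depends only on $R$, $k_0$ and $W$. If $C\eps\le1/2$, then $A_k\le\max(A_{k_0},2C')$ for all $k$. Returning to \eqref{eq:T}, we find that, uniformly over these $h$,
\begin{equation}\label{eq:tail}
\int_0^1(V1_{\{V>M\}})(W+h)\le C''M^{-c_0/2},\qquad M\ge1.
\end{equation}

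We apply Lemma \ref{le:crit} with $b_0=0$, $\kappa=0$ and $g=1$, so that now $\beta=1/4$. Let $M_k=2^{k/32}$ and $u_k=b1_{\{V\le M_k\}}$. Let $f_k$ be a standard approximation of $u_k$ with $M_k\E\,\Xi_{(u_k-f_k)/(2M_k)}\le4^{-k}$. Condition 2 follows from \eqref{eq:a} and the convergence $T_k\to0$. Condition 3 holds with $c=c_0/64$ by \eqref{eq:a} and \eqref{eq:tail}.

Finally, $|f_k|\le M_k$, and $V$ is the sum of a bounded function and a function of weak $L^d$ quasinorm at most $\eps$. By symmetric rearrangement and Hardy's inequality, $V$ has the form bound $(C(d)\eps^2,g')$ with a constant $g'$. The same is then true of all $f_k$. So condition 1 holds for the least even $m\ge(4d+12)/c$ if $\eps$ is small, and Lemma \ref{le:crit} gives an order of at least $1/2$. If the upper limit is zero, then $\eps$ can be taken arbitrarily small and $m$ arbitrarily large.
\end{proof}

In Lemma \ref{le:bump} it was essential that the centre $z$ does not move. The proof of Theorem \ref{th:counter} uses bumps that move fast along straight lines.

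Let $d\ge2$ and $D=(0,1)\times\R^d$. From now on $\|\cdot\|$ is the norm of $L^1(D)$. A \emph{triple} $(\rho,b,R)$ consists of a positive continuous function $\rho$ on $D$, a bounded Borel field $b$ with compact support in $D$, and a field $R\in L^1(D)$, such that
$$\partial_t\rho+\dv(b\rho+R)=\tfrac12\Delta\rho$$
in the sense of distributions on $D$.

\begin{lemma}\label{le:step}
There are $c,C>0$, depending only on $d$, with the following property. Let $(\rho,b,R)$ be a triple, $\eps\in(0,1]$ and $\eta>0$. For all sufficiently small $r>0$ there is a triple $(\rho+\theta,b+w,\widetilde R)$ such that
\begin{enumerate}[{1.}]
\item $\theta$ and $w$ are continuous and supported in a compact subset of $D$ independent of $r$;
\item $\int\theta(t,x)\,dx=0$ and $\int|\theta(t,x)|\,dx\le\eta$ for all $t$;
\item $\dv w=0$, $|w|\le C\eps/r$, each $w(t,\cdot)$ is supported in a ball of radius $2r$, and $w(t,\cdot)=0$ outside a closed set of times $P$ whose measure tends to $0$ as $r\to0$;
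\item $\|\widetilde R\|\le(1-c\eps^2)\|R\|+\eta$ and $\|(b+w)(\rho+\theta)-b\rho\|\le C\eps^2\|R\|+\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to prove this with $C\eta$ in place of $\eta$.

{\bf Step 1: segments.} For a point $x_i$, a unit vector $e_i$ and a small $\ell>0$, put $s=\ell^2$, $x_i'=x_i+\ell e_i$ and
$$F_i=\ell e_i\int_0^1\psi_s(\cdot-x_i-u\ell e_i)\,du,\qquad\text{so that}\quad\dv F_i=\psi_s(\cdot-x_i)-\psi_s(\cdot-x_i').$$
For small $\ell$ there are finitely many $x_i,e_i$ and nonzero functions $0\le a_i\in C_c(0,1)$ such that
\begin{equation}\label{eq:seg}
\Bigl\|R-\sum_ia_iF_i\Bigr\|\le\eta,\qquad\ell\sum_i\|a_i\|_1\le\|R\|+\eta,\qquad s\sum_i\|a_i\|_1\le\eta.
\end{equation}
To see this, approximate $R$ by a finite sum of fields $a(t)1_Q(x)e$ with disjoint supports, where $Q$ is a cube and $|e|=1$. Replace $1_Q$ by its convolution with $\int_0^1\psi_s(\cdot-u\ell e)\,du$, and replace the convolution by a Riemann sum. The third inequality follows from the second.

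{\bf Step 2: pulses.} Let $n$ be large and $m_i=\|a_i\|_1/n$. Choose distinct times $t_{il}$, $1\le l\le n$, with $(l-1)m_i<\int_0^{t_{il}}a_i<lm_i$. Put $A=\eps+\mathcal I/(4\eps)$. For small $r$ the intervals $P_{il}=[t_{il},\,t_{il}+2r^2+\ell r/A]$ are disjoint; let $P$ be their union.

On $P_{il}$ define $\phi^{il}_t=\psi_{\lambda(t)}(\cdot-z(t))$ in three phases. First $z=x_i$, and $\lambda$ decreases linearly from $s$ to $r$ in time $r^2$. Then $\lambda=r$, and $z$ moves to $x_i'$ with velocity $Ae_i/r$. Finally $\lambda$ increases linearly to $s$ in time $r^2$. Let $\phi^{il}$ be constant in time before and after $P_{il}$. Then
$$\partial_t\phi^{il}+\dv j^{il}=0,\qquad j^{il}=\bigl(\dot z+\dot\lambda\,(x-z)/\lambda\bigr)\phi^{il}.$$
We set
$$\theta=\sum_{i,l}m_i\bigl(\phi^{il}_t-\psi_s(\cdot-x_i)\bigr)+\sum_i\Bigl(\int_0^ta_i\Bigr)\dv F_i.$$
This function is continuous and vanishes for $t$ near $0$ and $1$. We have $\theta=\theta'+\sum_{i,l}m_i1_{P_{il}}\phi^{il}$, where $\theta'(t,\cdot)$ is a linear combination of the functions $\psi_s(\cdot-x_i)$ and $\psi_s(\cdot-x_i')$ with coefficients $O(1/n)$, uniformly in $t$ and $r$. So we can fix $n$ for which assertion 2 holds, $\rho+\theta>0$, and $\|\nabla\theta'\|+\|b\theta\|\le\eta$.

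Let $Z_i$ be a smooth divergence-free field, bounded by $C$, supported in $B_2$ and equal to $e_i$ on $B_1$. In the second phase of $P_{il}$ put
$$w(t,x)=\frac\eps r\,\zeta(t)\,Z_i\Bigl(\frac{x-z(t)}r\Bigr),$$
and put $w=0$ at all other times. Here $\zeta$ is continuous with values in $[0,1]$, vanishes at both ends of the phase, and equals $1$ except within $r^2$ of them. Assertions 1 and 3 hold, and $\|w\|\le Cr^{d-1}$.

{\bf Step 3: the new error.} We obtain a triple by setting
\begin{multline*}
\widetilde R=\Bigl(R-\sum_ia_iF_i\Bigr)+\Bigl(\tfrac12\nabla\theta'-b\theta-w\rho-w\theta'\Bigr)\\
+\sum_{i,l}m_i1_{P_{il}}\Bigl(j^{il}+\tfrac12\nabla\phi^{il}-w\phi^{il}\Bigr).
\end{multline*}
For small $r$ the first two brackets have norm at most $C\eta$. In each $P_{il}$ the times at which $\zeta\ne1$, including the first and third phases, have measure at most $4r^2$. They contribute at most $m_i(2s+C(A+1)r)$ to the norm of the last sum. By \eqref{eq:seg}, the total of these contributions is at most $3\eta$ for small $r$.

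When $\zeta=1$ we use the inequality $|u+v|\le|u|+u\cdot v/|u|+|v|^2/(2|u|)$ and the identity $\int\nabla\psi=0$:
\begin{multline*}
\int\bigl|j^{il}+\tfrac12\nabla\phi^{il}-w\phi^{il}\bigr|\,dx=\frac1r\int\bigl|(A-\eps)e_i\psi+\tfrac12\nabla\psi\bigr|\,dx\\
\le\frac1r\Bigl(A-\eps+\frac{\mathcal I}{8(A-\eps)}\Bigr)=\frac{A-\eps/2}r.
\end{multline*}
This part of the pulse lasts at most $\ell r/A$. Hence, by \eqref{eq:seg},
$$\|\widetilde R\|\le\Bigl(1-\frac\eps{2A}\Bigr)\|R\|+C\eta.$$
In the same way $\sum_{i,l}m_i\|1_{P_{il}}w\phi^{il}\|\le(\eps/A)(\|R\|+\eta)$, and the other terms of $(b+w)(\rho+\theta)-b\rho$ have already been estimated. Since $\eps/A\asymp\eps^2$, assertion 4 follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:counter}]
We may assume that $\eps\le1$, and it suffices to obtain a drift of norm at most $C\eps$. For $a=1,2$ let $\rho^a_0(t,\cdot)$ be the Gaussian density with mean $ty_a$ and covariance $(1-t){\rm Id}$. Then $(\rho_0^a,\,0,\,y_a\rho_0^a+\nabla\rho_0^a)$ is a triple. We construct triples $(\rho_k^a,b_k,R_k^a)$, $a=1,2$, with a common drift $b_k$.

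Let $d\ge3$. At step $k\ge1$ apply Lemma \ref{le:step} to the triple with $a\equiv k\pmod2$, with parameters $\eps_k=\eps k^{-1/2}$, $\eta=2^{-k}$ and a radius $s_k$. Denote the increment of the drift by $w_k$. In the other triple keep $\rho$, add $w_k$ to the drift, and replace $R$ by $R-w_k\rho$. Choose $s_k$ so small that this last term has norm $\|w_k\rho\|\le2^{-k}$ and, for $k\ge2$, that $\eps_k/s_k\ge2\eps_{k-1}/s_{k-1}$.

By assertion 3 of the lemma and this geometric growth, at each point any finite sum of the $|w_k|$ is at most $C$ times the largest $\eps_k/s_k$ among its nonzero terms. Therefore
$$\sup_t\Bigl\|\sum_{k=K}^{K'}w_k(t,\cdot)\Bigr\|_d^d\le C\sum_{k\ge K}\eps_k^d.$$
As $d\ge3$, the fields $b_k$ converge in $C([0,1],L^d)$ to a divergence-free field $b$ of norm at most $C\eps$, and $b(0,\cdot)=0$.

Fix $a$ and put $N_k=\|R_k^a\|$. We have $N_k\le(1-c\eps_k^21_{\{k\equiv a\}})N_{k-1}+2^{-k}$. Hence $N_k$ converges and $\sum_{k\equiv a}\eps_k^2N_{k-1}<\infty$. Since $\sum_{k\equiv a}\eps_k^2=\infty$, it follows that $N_k\to0$. By assertion 4 the sequence $b_k\rho_k^a$ converges in $L^1(D)$, and by assertion 2 the sequence $\rho_k^a-\rho_0^a$ converges in $C([0,1],L^1)$. In the limit we get probability densities $\rho^a(t,\cdot)$ with
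$$\partial_t\rho^a+\dv(b\rho^a)=\tfrac12\Delta\rho^a,\qquad\|b\rho^a\|<\infty.$$
They form a weakly continuous curve of measures on $[0,1]$, going from the standard Gaussian measure to $\delta_{y_a}$.

For $d=2$ we take $\eps_k=\eps$ and, after step $k$, set the old drift $b_{k-1}$ equal to zero on the set of times $P_k$ from assertion 3. This changes $b_k\rho^a_k$ by at most $\|b_{k-1}\|_\infty|P_k|$ in norm, and we include the change in $R_k^a$. We choose $s_k$ so that this quantity and $|P_k|$ are also at most $2^{-k}$. Each $b_k(t,\cdot)$ is then equal to one of the $w_l(t,\cdot)$, and the sequence is eventually constant for almost every $t$. The limit has norm at most $C\eps$ in $L^\infty_tL^2_x$, and the rest of the argument is unchanged.

We now use the superposition principle \cite[Theorem 2.5]{T}. It states that a weakly continuous curve of probability measures $\mu_t$ solving this Fokker--Planck equation, with $\int_0^1\!\int|b|\,d\mu_t\,dt<\infty$, is the curve of marginals of a solution of the martingale problem for $\frac12\Delta+b\cdot\nabla$. Conditioning on $X_0$, we obtain for almost every $x$ a weak solution of \eqref{eq:main} with $X_0=x$ and $X_1=y_a$ almost surely.

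To reach every $x$, extend $b$ by zero to $t\in[-1,0]$. Start a Brownian motion from $x$ at time $-1$ and continue it from time $0$ by these solutions. This is possible because its law at time $0$ is absolutely continuous. Brownian scaling returns the time interval to $[0,1]$ and preserves the norm of $b$. It also rescales the points $y_a$, which were arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:lps}]
Let $d/p+2/q\le1$ and $(p,q)\ne(d,\infty)$, so that $p>d\ge2$. By H\"older's inequality, Lemma \ref{le:morrey} applies to $b(t,\cdot)$ with $\sigma=2-2d/p$ and $a=C\|b(t,\cdot)\|_p^2$. Since $4/\sigma\le q$, the function $a^{2/\sigma}$ is integrable in $t$. Thus $b\in\HH(2/\sigma,g)$ for some $g$, and Theorem \ref{th:general} applies.

Let $(p,q)=(d,\infty)$, and take the drift from Theorem \ref{th:counter} with $y_1\ne y_2$. For each $x$ and almost every Brownian path, the equation has a solution ending at $y_1$ and another ending at $y_2$.

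Finally, let $d/p+2/q>1$. We use a variant of the example in \cite[Remark 1.11]{GG}. Choose $\lambda\in(0,1/2)$ with $\lambda(1+d/p)>1-1/q$, let $e$ be a unit vector, and put
$$b(t,x)=\lambda t^{\lambda-1}\operatorname{sign}(x\cdot e)\,1_{\{|x|\le2t^\lambda\}}\,e,\qquad t>0.$$
Then $b\in L^q_tL^p_x$. Almost surely $|W_t|<t^\lambda$ for all small $t>0$. On such a time interval both functions $W_t\pm t^\lambda e$ solve \eqref{eq:main} with $s=0$ and $x=0$.
\end{proof}

\end{document}
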